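# The bounds of von Koch and Cramér are optimal for Euler products satisfying the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $d$ we construct an Euler product $F$ over the rational primes, with the functional equation of a totally real field of degree $d$ and with all its nontrivial zeros on the critical line, such that
$$\limsup_{x\to\infty}\frac{|\pi_F(x)-\mathrm{Li}(x)|}{\sqrt x\,\log x}\ \ge\ \frac d{8\pi}-O(1).$$
The upper bound is $d/8\pi$. So in the Selberg class the Riemann hypothesis yields nothing better than von Koch's error term, and Schoenfeld's constant is asymptotically sharp in the degree. Cramér's bound for gaps between primes is also optimal. Both results come from a converse theorem: a single one-sided inequality for $F'/F$ is enough, after a small change in the Euler factors, to obtain a functional equation and the Riemann hypothesis.

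## 1. Introduction

This paper asks how small an error term in the prime number theorem can be deduced from an Euler product, a functional equation and the Riemann hypothesis (RH).

Explicit estimates such as those of Fiori, Kadiri and Swidinsky [FKS] and Fiori and Jaskari [FJ] were limited by the available zero-free regions. The proof of RH by Alpöge and Claude (see [Ba] and [Liu, Theorem 1.1]) removes that limit. The benchmark is now von Koch's estimate [vK] in the form given by Schoenfeld [Sc],
$$|\pi(x)-\mathrm{li}(x)|<\frac1{8\pi}\sqrt x\log x\qquad(x\ge2657),\tag{1}$$
together with Cramér's bound $p_{n+1}-p_n\ll\sqrt{p_n}\log p_n$ [Cr]. Both are believed to be far from the truth, yet their orders of magnitude have not changed since 1901 and 1920. We show that the three properties above cannot change them. Our results are as follows.

- Theorem 3 converts a one-sided bound for the logarithmic derivative of an Euler product into a nearby Euler product that satisfies a functional equation and RH.
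- Theorem 4 and Corollary 16 show that the order in (1) is attained by such Euler products, and that the best constant in degree $d$ is $d/8\pi+O(1)$.
- Theorem 5 shows that gaps of order $d\sqrt x\log x$ occur, which is the largest possible order.

### 1.1. Notation

We write $s=\sigma+it$, $\ell(t)=\log(|t|+2)$ and $\hat g(u)=\int g(t)e^{iut}dt$. The distance from $y$ to $\mathbb Z$ is $\|y\|$. For a real sequence $b=(b_p)$ indexed by the primes, with $|b_p|\le1$, put
$$F_b(s)=\prod_p(1-p^{-s})^{-1}(1-b_pp^{-s})^{-1},\qquad -\frac{F_b'}{F_b}(s)=\sum_n\frac{\Lambda_b(n)}{n^s}.$$
Thus $\Lambda_b(p^k)=(1+b_p^k)\log p$, and $0\le\Lambda_b\le2\Lambda$. The choice $b=0$ gives $\zeta$. A quadratic character gives the zeta function of a quadratic field, in which $p$ is counted twice, once or not at all. Define
$$\psi_b(x)=\sum_{n\le x}\Lambda_b(n),\quad \theta_b(x)=\sum_{p\le x}\Lambda_b(p),\quad \pi_b(x)=\sum_{p\le x}(1+b_p),\quad E_b(x)=\frac{\psi_b(x)-x}{\sqrt x\log^2x}.$$

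For positive integers $d,q$ let $G(s)=q^{s/2}\big(\pi^{-s/2}\Gamma(s/2)\big)^d$. We write $b\in\mathcal R(d,q)$ if
$$\xi_b(s)=s(s-1)G(s)F_b(s)$$
extends to an entire function of order one, satisfies $\xi_b(s)=\xi_b(1-s)$, and has all its zeros on $\sigma=1/2$. Put $\mathcal R(d)=\bigcup_q\mathcal R(d,q)$. For $b\in\mathcal R(d)$, the function $F_b$ lies in the Selberg class [Se], has degree $d$, has a simple pole at $1$, and has non-negative coefficients.

### 1.2. Comparisons to Other Work

Lee and Nosal [LN] refined Schoenfeld's bounds in their lower-order terms. Carneiro, Milinovich and Soundararajan [CMS] improved the constant in Cramér's bound. Versions for number fields are in [GM] and [GMP]. A pair correlation hypothesis would give $\psi(x)-x=o(\sqrt x\log^2x)$ [HB].

In the other direction, Littlewood [Lit] proved $\psi(x)-x=\Omega_\pm(\sqrt x\log\log\log x)$. Montgomery [Mo] conjectured that the maximal order is $\sqrt x(\log\log\log x)^2$. We know of no published $L$-function satisfying RH for which von Koch's order is attained.

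The closest result in spirit is that of Diamond, Montgomery and Vorhauer [DMV]. They showed that de la Vallée Poussin's error term is optimal for Beurling primes. Their primes are arbitrary real numbers, and their zeta function has no functional equation. The idea of selecting primes at random, used in Lemma 10, comes from their work.

Several other ingredients have known sources.

- Positivity criteria for RH are due to Weil [We] and, in the form used here, appear in Lagarias [La]. Gonçalves [Go] relates such positivity to summation formulas.
- Zeros are defined as level crossings of a phase in Gonek's finite Euler products [Gk].
- Corrections are shared between nodes in time and nodes in frequency by Kulikov, Nazarov and Sodin [KNS].
- Zeros lying on a lattice are the obstruction described by the Alternative Hypothesis [LR].

### 1.3. Our converse theorem

**Definition 1.** Put $D_b(s)=\sum_n\Lambda_b(n)n^{-s}-\frac1{s-1}$. We call $b$ *admissible of degree $d_0$* if $D_b$ extends holomorphically to $\sigma>1/2$ and satisfies there
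$$\operatorname{Re}D_b(s)\le\tfrac12d_0\,\ell(t)+O(1).\tag{2}$$

**Remark 2.** Every $b\in\mathcal R(d)$ is admissible of degree $d$. Indeed $D_b=G'/G+1/s-\xi_b'/\xi_b$, and the Hadamard product gives $\operatorname{Re}\xi_b'/\xi_b>0$ for $\sigma>1/2$. Stirling's formula then gives (2) for $\sigma\le2$, and $D_b$ is bounded for $\sigma\ge2$.

Our first result says that this necessary condition is nearly sufficient.

**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le1/4$, let $b$ be admissible of degree $d_0$ with $-1\le b_p\le1/2$, and let $d\ge d_0+C/\varepsilon$ be an integer. For every sufficiently large $q$ there is $b'\in\mathcal R(d,q)$ such that*

1. *$\limsup_{x\to\infty}|E_{b'}(x)-E_b(x)|\le\varepsilon$;*
2. *$b'_p=-1$ whenever $b_p=-1$;*
3. *$|b'_p-b_p|\le2p^{-1/2+\varepsilon}$ for all $p$.*

*If $\sum_{p\le x}\|b_p\|\ll x^{3/5}$, then we may instead require 1, 2 and*

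3′. *$\sum_{p\le x}|b'_p-b_p|\ll x^{3/5}$, and $b'_p\in\{-1,0,1\}$ for all but $O(x^\varepsilon)$ primes $p\le x$.*

The proof is in Section 2. It does not use RH for $\zeta$.

### 1.4. Our optimality theorems

Call $b$ *$\varepsilon$-integral* if $b_p\in\{-1,0,1\}$ for all but $O(x^\varepsilon)$ primes $p\le x$, and $b_p=0$ for all but $O(x^{3/5})$ of them. Up to a negligible set, $\pi_b$ then counts the ordinary primes with a few deleted and a few doubled.

In the next two theorems $C'$ is a suitable absolute constant and $0<\varepsilon\le1/4$. Parts (a) are the classical upper bounds, and parts (b) are the new statements.

**Theorem 4.** *(a) Every $b\in\mathcal R(d)$ satisfies $\limsup_{x\to\infty}|E_b(x)|\le d/8\pi$.*

*(b) For every integer $d>C'/\varepsilon$ there is $b\in\mathcal R(d)$ with*
$$\limsup_{x\to\infty}E_b(x)\ge\frac{d-C'/\varepsilon}{8\pi},\qquad\liminf_{x\to\infty}E_b(x)\le-\frac{d-C'/\varepsilon}{8\pi}.$$
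*We may require in addition either that $b_p\to0$, or that $b$ is $\varepsilon$-integral.*

**Theorem 5.** *(a) There is an absolute constant $c$ such that, for $b\in\mathcal R(d)$ and large $x$, we have $\pi_b(x+cd\sqrt x\log x)>\pi_b(x)$.*

*(b) For every integer $d>C'/\varepsilon$ there are an $\varepsilon$-integral $b\in\mathcal R(d)$ and arbitrarily large $x$ with*
$$\pi_b\big(x+\tfrac1{800}d\sqrt x\log x\big)=\pi_b(x).$$

The sequences needed for these theorems are built in Section 3, and the proofs are completed in Section 4.

**Remark 6.** Parts (b) use RH for $\zeta$, which we quote from [Liu, Theorem 1.1]. They do not improve (1) for $\zeta$ itself, and they give no evidence that (1) is sharp for $\zeta$. The Euler products are artificial, and their degree is large.

The theorems show that an improvement of either order of magnitude for $\zeta$ must use a property that fails in $\mathcal R(d)$, such as having degree one. In particular, the analogue of Montgomery's conjecture is false in the Selberg class, even for functions satisfying RH. We have not computed $C$ or $C'$, and we have not made every $b_p$ an integer.

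## 2. A Converse Theorem for the Riemann Hypothesis

Admissibility provides a positive measure that behaves like a set of zeros with fractional multiplicities. We round its distribution function to an integer, which creates an error $r(t)$ with $|r|\le1/2$.

The part of $r$ with frequency below about $A\log|t|$ is cancelled by moving the zeros. The part with higher frequency $u$ is cancelled by changing the Euler factors at the primes near $e^u$. Each correction affects the other, so we find them together as a fixed point.

Throughout this section $b$ is as in Theorem 3. Implied constants may depend on $b$, $d$ and the parameter $A$ below, but not on $r$.

### 2.1. Preliminary Lemmas

**Lemma 7.** *We have $\psi_b(x)=x+O(x^{4/5})$. For $g\in C_c^\infty(0,\infty)$ and real $y$,*
$$\sum_n\frac{\Lambda_b(n)}{n^{1+iy}}g(\log n)-\int_0^\infty g(u)e^{-iyu}du\ \ll\ \ell(y)\int_0^\infty|g''(u)|e^{-u/4}du.\tag{3}$$

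*Proof.* Apply the Borel–Carathéodory theorem to (2) on the discs with centre $2+it$ and radii $5/4$ and $7/5$. This gives $D_b(s)\ll\ell(t)$ for $\sigma\ge3/4$. The first claim follows from Perron's formula.

The left side of (3) equals
$$\frac1{2\pi i}\int_{(1)}D_b(1+iy+w)\tilde g(w)\,dw,\qquad\tilde g(w)=\int g(u)e^{wu}du=\frac1{w^2}\int g''(u)e^{wu}du.$$
Move the line of integration to $\operatorname{Re}w=-1/4$. ∎

For real $z>0$ let $k_z(\tau)=z/(z^2+\tau^2)$, so that $\hat k_z(u)=\pi e^{-z|u|}$. Put
$$P(z)=\frac{G'}G(s)+\frac1s-D_b(s),\qquad s=\tfrac12+z.\tag{4}$$

**Lemma 8.** *There is a constant $B$, independent of $q$, such that for $\log q>B$ there is an even positive measure $\nu$ on $\mathbb R$ with*
$$P(z)=\int k_z\,d\nu\quad(z>0),\qquad 2\pi\,d\nu(t)\ge\big((d-d_0)\ell(t)+\log q-B\big)dt,$$
*and $\nu([t,t+1])\ll_q\ell(t)$.*

*Proof.* By Stirling's formula and (2),
$$2\operatorname{Re}P(x+it)\ge(d-d_0)\ell(t)+\log q-B>0\qquad(x>0).$$
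Also $P(x)=o(x)$ as $x\to+\infty$. Herglotz's theorem therefore gives
$$\operatorname{Re}P(x+it)=\int k_x(t-\tau)\,d\nu(\tau),$$
where $\nu$ is the weak limit of $\pi^{-1}\operatorname{Re}P(x+it)\,dt$ as $x\downarrow0$. This proves the lower bound. Since $P$ is real on the real axis, $\nu$ is even and the formula for $P(z)$ holds. Finally, $\nu([t,t+1])\ll\operatorname{Re}P(1+it)\ll_q\ell(t)$. ∎

### 2.2. From a rounding error to a perturbation of the primes

Fix $A\ge32$. Fix $U_0\ge A$ such that $u\le e^{u/A}$ for $u\ge U_0$, and put
$$U_j=2^jU_0,\qquad T_j=e^{U_j/A}.$$
Let $\varphi$ be smooth, even, non-increasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and zero outside $(-2,2)$. Put $\varphi_0(u)=\varphi(u/U_0)$ and $\varphi_j(u)=\varphi(u/U_j)-\varphi(u/U_{j-1})$ for $j\ge1$. These functions form a partition of unity, and for $j\ge1$ the support of $\varphi_j$ lies in $U_j/2\le|u|\le2U_j$.

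Define $K_j$ by $\hat K_j=\varphi_j$. By scaling, with absolute constants,
$$\int|K_j'|\ll U_j,\qquad\int_{|t|\ge y}|K_j'(t)|\,dt\ll\frac1y.\tag{5}$$

Let $\mathcal B$ be the set of odd measurable functions $r$ with $|r|\le1/2$. For $r\in\mathcal B$ put $r_0=0$ and $r_j=r\mathbf 1_{[-T_j,T_j]}$ for $j\ge1$. Define
$$h_j=K_j'*(r-r_j)\quad(j\ge0),\qquad v_j(u)=u\varphi_j(u)\int_{-T_j}^{T_j}r(\tau)\sin(u\tau)\,d\tau\quad(j\ge1).$$
Fourier inversion gives $K_j'*r_j(t)=\frac1\pi\int_0^\infty v_j(u)\cos(ut)\,du$. The error made in replacing this integral by a sum over prime powers is
$$e_j(t)=\frac1\pi\sum_n\frac{\Lambda_b(n)}nv_j(\log n)\cos(t\log n)-K_j'*r_j(t).\tag{6}$$
Finally put
$$v=\sum_{j\ge1}v_j,\qquad\omega(y)=\frac{v(\log y)}{\sqrt y},\qquad\beta_p=(1+b_p)(1-\omega(p))-1.$$

**Lemma 9.** *There are absolute constants $C_1,C_2$ such that the following hold uniformly for $r\in\mathcal B$.*

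*(a) For $y\ge1$ we have $|\omega(y)|\le y^{-1/2+3/A}\le y^{-2/5}$ and $|\omega(y)|\le1/4$. Hence $\beta_p\in[-1,1]$.*

*(b) $\sum_{j\ge0}\sup_r|h_j(t)|\le C_1A\,\ell(t)+O(1)$.*

*(c) $\sum_{j\ge1}\sup_r|e_j(t)|\le\ell(t)+O(1)$.*

*(d) $\big|\sum_{n\le x}\Lambda_b(n)\omega(n)\big|\le C_2A^{-1}\sqrt x\log^2x+O(\sqrt x\log x)$.*

*Proof.* (a) If $j\ge1$ and $\varphi_j(u)\ne0$ with $u>0$, then $u\ge U_0$ and $T_j\le e^{2u/A}$. So $v$ vanishes on $[0,U_0]$, and
$$|v(u)|\le ue^{2u/A},\qquad v'(u)\ll ue^{4u/A}.\tag{7}$$
The claims follow from the choice of $U_0$.

(b) By (5) we always have $h_j\ll U_j$, so the terms $j=0,1$ are $O(1)$. Let $j\ge2$. If $|t|>T_{j-1}$, then $U_j\le2A\log|t|$, so these terms sum to at most an absolute multiple of $A\,\ell(t)$. If $|t|\le T_{j-1}=\sqrt{T_j}$, then $t$ is at distance at least $T_j/2$ from the support of $r-r_j$, and (5) gives $h_j(t)\ll1/T_j$.

(c) Expand $\sin(u\tau)\cos(ut)$ into exponentials and apply (3) with $g(u)=u\varphi_j(u)$ and $y=\pm t\pm\tau$. Integrating over $\tau$ gives
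$$e_j(t)\ll T_je^{-U_j/8}\ell(|t|+T_j)\ll e^{-U_j/16}\ell(t).$$
For a suitable fixed $J$, the terms with $j>J$ therefore sum to at most $\ell(t)$. Each of the remaining terms is bounded, by (6).

(d) Put $L=\log x$. By partial summation, Lemma 7 and (7), the sum equals $\int_0^Le^{u/2}v(u)\,du+O(\sqrt x)$. The integral is
$$\sum_{j\ge1}\int_{-T_j}^{T_j}r(\tau)\operatorname{Im}\int_0^Lu\varphi_j(u)e^{(1/2+i\tau)u}du\,d\tau.$$
Only those $j$ with $T_j\le x^{2/A}$ contribute. Integrate by parts in $u$. Since the supports of the $\varphi_j$ have bounded overlap, the absolute values of the inner integrals sum to $\ll\sqrt xL/(1+|\tau|)$, with an absolute constant. Now integrate over $|\tau|\le x^{2/A}$. ∎

### 2.3. From real coefficients to integer coefficients

This subsection is needed only for conclusion 3′. Here $X$ runs through $1,2,4,\dots$.

**Lemma 10.** *Suppose that $\sum_{p\le x}\|b_p\|\ll x^{3/5}$. There are continuous maps $R_p:[-1,1]\to[-1,1]$, fixing $-1$, $0$ and $1$, with the following property. Put $\delta_p=R_p(\beta_p)-\beta_p$. Then, uniformly for $r\in\mathcal B$, $t\in\mathbb R$ and $X<x\le2X$,*
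$$\sum_{X<p\le2X}|\delta_p|\ll X^{3/5},\qquad\sum_{X<p\le x}\frac{\delta_p\log p}{\sqrt p}\cos(t\log p)\ll X^{-1/10}\ell(t),\tag{8}$$
*and $R_p(\beta_p)\in\mathbb Z$ for all but $O(X^{5/A})$ primes in $(X,2X]$.*

*Proof.* Choose independent random variables $\eta_p$, uniform on $[0,1-1/p]$, and put
$$R_p(y)=p\int_0^{1/p}\lfloor y+\eta_p+w\rfloor\,dw.$$
This map fixes the integers, is non-decreasing, and has Lipschitz constant at most $p$. Its value is an integer unless $\|y+\eta_p\|<1/p$. It equals the integer nearest to $y$ with probability at least $1-2\|y\|$. Hence, for fixed $y$,
$$|R_p(y)-y|\le1,\qquad\mathbb E|R_p(y)-y|\le3\|y\|,\qquad\mathbb E\big(R_p(y)-y\big)\ll1/p.$$
By hypothesis and Lemma 9(a), $\sum_{X<p\le2X}\|\beta_p\|\ll X^{3/5}$ for every $r$.

We first reduce to finitely many $r$. Let $X$ be large and put $T=(2X)^{2/A}$. The vector $(\beta_p)_{X<p\le2X}$ is determined by a bounded number of the functions
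$$u\mapsto\int_{-T_j}^{T_j}r(\tau)\sin(u\tau)\,d\tau\qquad(T_j\le T,\ |u-\log X|\le1).$$
The $k$th derivative of each is at most $T^{k+1}$ in absolute value. Truncate its Taylor series at degree $\lceil10T\rceil$ and round the coefficients to multiples of $e^{-T}$. The error is at most $X^{-5}$, and there are $\exp(O(T^2))$ possible results. So some set of $\exp(O(X^{4/A}))$ of the vectors $(\beta_p)$ approximates all of them to within $X^{-3}$ in every coordinate.

Fix a vector in this set, an integer $x\in(X,2X]$, and $t\in X^{-1}\mathbb Z$. We have three tail estimates.

- The second sum in (8) has mean $O(X^{-1/2})$, variance $O(X^{-2/5}\log^2X)$, and terms of size $O(X^{-1/2}\log X)$. By Bernstein's inequality, its absolute value exceeds $2X^{-1/10}\ell(t)$ with probability at most $\exp(-X^{1/6}\ell(t))$.
- The first sum in (8) has mean $O(X^{3/5})$. By Chernoff's bound, it exceeds a suitable constant times $X^{3/5}$ with probability at most $\exp(-X^{3/5})$.
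- The number of $p\in(X,2X]$ with $\|\beta_p+\eta_p\|<2/p$ has mean $O(1)$. It exceeds $X^{5/A}$ with probability at most $\exp(-X^{5/A})$.

Since $4/A\le1/8$, these probabilities have a finite sum over all the vectors, all $x$, all $t$ and all $X$. By the Borel–Cantelli lemma, some choice of $(\eta_p)$ avoids all three events for all large $X$.

Passing to a general $r$ changes each $\delta_p$ by $O(X^{-2})$. Passing to a general $t$ changes the second sum by $O(X^{-1/2}\log X)$. Both changes are negligible, and the finitely many small $X$ affect only the implied constants. ∎

### 2.4. From a positive measure to a set of zeros

*Proof of Theorem 3.* Take $A=\max(32,5/\varepsilon,C_2/\varepsilon)$. For $r\in\mathcal B$ define $b'=b'(r)$ as follows. To obtain conclusion 3, put $b'_p=\beta_p$ and $\delta_p=0$. To obtain conclusion 3′, put $b'_p=R_p(\beta_p)$. In both cases (8) holds.

**Step 1: the conclusions on $b'$.** Conclusions 2, 3 and 3′ follow, for every $r$, from Lemma 9(a) and Lemma 10. Put
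$$c(n)=\Lambda_{b'}(n)-\Lambda_b(n)(1-\omega(n)).\tag{9}$$
Then $c(p)=\delta_p\log p$ and $|c(n)|\le5\Lambda(n)$. By (8) with $t=0$ and partial summation, $\sum_{n\le x}c(n)\ll\sqrt x$. Conclusion 1 now follows from Lemma 9(d).

It remains to find $r$ with $b'(r)\in\mathcal R(d,q)$. For $k\ge2$ we have
$$|c(p^k)|\le\big(k|b'_p-b_p|+2|\omega(p^k)|\big)\log p\ll k\big(|\delta_p|+p^{-2/5}\big)\log p.$$
Define
$$e_*(t)=-\frac1\pi\sum_{X=1,2,4,\dots}\ \sum_{X<p\le2X}\ \sum_{k\ge1}\frac{c(p^k)}{p^{k/2}}\cos(kt\log p).$$
By (8), the block with index $X$ is $O(X^{-1/10}\ell(t))$. Each block is also bounded by a constant depending on $X$. As in Lemma 9(c), this gives $|e_*(t)|\le\ell(t)+O(1)$.

Therefore the even function
$$g_r=-\sum_{j\ge0}h_j+\sum_{j\ge1}e_j+e_*$$
satisfies
$$|g_r(t)|\le m(t):=(C_1A+2)\ell(t)+B_1,$$
where $B_1$ is independent of $r$ and $q$.

Suppose that $r^{(n)}\to r$ almost everywhere in $\mathcal B$. Then each $h_j$, each $e_j$ and each block of $e_*$ converges pointwise. Their majorants are summable and independent of $r$, so $g_{r^{(n)}}\to g_r$ pointwise.

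**Step 2: the fixed point.** Choose $C$ so that $C/\varepsilon\ge2\pi(C_1A+2)$. For large $q$, Lemma 8 gives
$$d\nu(t)\ge(m(t)+1)\,dt.\tag{10}$$
Let $\mathcal K$ be the set of odd functions $f$ such that $|f(t_2)-f(t_1)|\le\int_{t_1}^{t_2}m$ whenever $t_1<t_2$. It is convex, and it is compact for locally uniform convergence.

For $f\in\mathcal K$ and $t>0$ put
$$M_f(t)=\tfrac12\nu(\{0\})+\nu((0,t])+f(t),\qquad N_f(t)=\lfloor M_f(t)+\tfrac12\rfloor,$$
and extend both to odd functions. By (10), $M_f$ is strictly increasing. So $N_f$ is non-decreasing and integer-valued, and $r_f=N_f-M_f$ lies in $\mathcal B$.

The function $M_f$ takes values in $\frac12+\mathbb Z$ at only countably many points. Hence $f_n\to f$ implies $r_{f_n}\to r_f$ almost everywhere. By Step 1 and dominated convergence, the map
$$f\longmapsto\Big(t\mapsto\int_0^tg_{r_f}\Big)$$
is a continuous map from $\mathcal K$ to itself. By the Schauder–Tychonoff theorem it has a fixed point $f$. Put $r=r_f$, $N=N_f$ and $b'=b'(r)$. Then
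$$dN=d\nu+g_r\,dt+dr.\tag{11}$$

**Step 3: the explicit formula.** Let $z>1/2$ be real and put $s=\frac12+z$. The kernels $\sum_{j\le J}K_j$ form an approximate identity as $J\to\infty$, so
$$\int k_z\,dr=-\int k_z'\,r=\lim_{J\to\infty}\sum_{j\le J}\int k_z\cdot(K_j'*r).$$
We have $K_j'*r-h_j=K_j'*r_j$, and this vanishes for $j=0$. Using (6) and $\hat k_z(u)=\pi e^{-z|u|}$, we find
$$\int k_z\,(g_r\,dt+dr)=\sum_{j\ge1}\int k_z\cdot(K_j'*r_j+e_j)+\int k_ze_*=\sum_n\frac{\Lambda_b(n)\omega(n)-c(n)}{n^s}.$$
By (9) the numerator is $\Lambda_b(n)-\Lambda_{b'}(n)$. Together with (11), Lemma 8 and (4), this gives
$$\int k_z\,dN=\frac{G'}G(s)+\frac1s+\frac1{s-1}+\frac{F_{b'}'}{F_{b'}}(s).\tag{12}$$

Let $\gamma$ run through the jumps of $N$ on $(0,\infty)$, counted with multiplicity, and put
$$\Xi(z)=z^{2N(0+)}\prod_\gamma\Big(1+\frac{z^2}{\gamma^2}\Big).$$
Since $t\ll N(t)\ll_q t\log t$ for large $t$, this is an entire function of order one. It is even, and all its zeros are purely imaginary.

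The left side of (12) is $\Xi'/\Xi(z)$. Hence $\xi_{b'}(s)$ is a nonzero constant multiple of $\Xi(s-\frac12)$ for real $s>1$, and so for $\sigma>1$. Thus $b'\in\mathcal R(d,q)$. ∎

## 3. Admissible Euler Products with Irregular Primes

In this section we use RH for $\zeta$. By Remark 2, the sequence $b=0$ is admissible of degree $1$.

### 3.1. A preliminary lemma

Fix a smooth function $\Theta$ that vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$.

**Lemma 11.** *For $U\ge2$ and $0<\operatorname{Re}z\le2$,*
$$\sum_n\frac{\Lambda(n)}{n^{1+z}}\Theta(\log n-U)=\int_0^\infty\Theta(u-U)e^{-zu}du+O\big(e^{-U/2}\ell(\operatorname{Im}z)\big).\tag{13}$$
*For $x\ge100$ and real $\tau$,*
$$\sum_{n\le x}\frac{\Lambda(n)}{n^{1/2-i\tau}}=\frac{x^{1/2+i\tau}}{1/2+i\tau}+O\big(\log^3(x+|\tau|)\big).\tag{14}$$

*Proof.* For $\operatorname{Re}w<0$ put $\tilde\Theta(w)=\int\Theta(u)e^{wu}du$. This is $O(|w|^{-2})$ for $-3\le\operatorname{Re}w\le-1/2$. The sum in (13) equals
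$$\frac1{2\pi i}\int_{(a)}-\frac{\zeta'}\zeta(1+z+w)\tilde\Theta(w)e^{wU}dw,\qquad-\operatorname{Re}z<a<0.$$
Move to the line $\operatorname{Re}(1+z+w)=1/4$, on which $\zeta'/\zeta$ has logarithmic growth. The pole of $\zeta$ gives the main term. The zeros and the new line give the error term.

For (14), use Perron's formula truncated at height $x+2|\tau|$. Move to the line at distance $1/\log x$ to the right of the critical line. There $\zeta'/\zeta(s)\ll\ell(t)\log x$. ∎

### 3.2. From a lattice of zeros to a large error term

**Proposition 12.** *For every $\kappa\ge1$ there is a sequence $b$, admissible of degree $\kappa+2$, with $|b_p|\le1/2$, $b_p\to0$, $\sum_{p\le x}|b_p|\ll x^{3/5}$, and*
$$\limsup_{x\to\infty}E_b(x)\ge\frac\kappa{8\pi},\qquad\liminf_{x\to\infty}E_b(x)\le-\frac\kappa{8\pi}.$$

*Proof.* **The construction.** The function $\psi(x)-x$ changes sign infinitely often [Lit], and all its jumps are upward. So it has arbitrarily large zeros. Choose such zeros $x_1<x_2<\cdots$, with $x_1$ large in terms of $\kappa$ and each $x_k$ large in terms of its predecessors. Put
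$$L_k=\log x_k,\qquad H_0=1,\qquad H_k=\sqrt{x_k}/L_k^4,\qquad\alpha_k=(-1)^k\pi/2.$$
Fix an even Schwartz function $\Phi\ge0$ with $\hat\Phi(0)=1$ and $\hat\Phi$ supported in $[-1,1]$. Put $a_k=(\mathbf 1_{(H_{k-1},H_k]}\log)*\Phi$. Let $\mu_k$ be $\kappa/2\pi$ times the sum of the signed measure
$$a_k(\tau)\Big(\frac{2\pi}{L_k}\sum_{m\in\mathbb Z}\delta_{(2\pi m+\alpha_k)/L_k}-d\tau\Big)$$
and its reflection in the origin. Here $\delta_y$ is the unit mass at $y$. This measure moves a smooth density of zeros onto a lattice.

By Poisson summation, the Fourier transform of $\mu_k$ is
$$V_k(u)=\frac\kappa\pi\operatorname{Re}\sum_{j\ne0}e^{-ij\alpha_k}\hat a_k(u+jL_k),\qquad\hat a_k(y)=\hat\Phi(y)\int_{H_{k-1}}^{H_k}e^{iy\tau}\log\tau\,d\tau.\tag{15}$$
In particular $V_k(u)=0$ for $|u|\le L_k-1$. The rapid decay of $\Phi$ gives
$$\int\log^n(x_k+|\tau|)\,d|\mu_k|\ll\kappa\sqrt{x_k}\,L_k^{n-3}\quad(0\le n\le3),\qquad\sum_k|\mu_k|([t,t+1])\ll\kappa\,\ell(t).\tag{16}$$
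The negative parts satisfy
$$\sum_kd\mu_k^-\le\frac\kappa{2\pi}\big(\log^+|\cdot|*\Phi\big)(\tau)\,d\tau\le\frac\kappa{2\pi}\big(\ell(\tau)+O(1)\big)d\tau.\tag{17}$$

Define
$$w(n)=-n^{-1/2}\sum_kV_k(\log n),\qquad b_p=w(p).$$
By (16), the $k$th term of $w(n)$ is $O(\kappa L_k^{-3}\sqrt{x_k/n})$, and it vanishes for $n\le x_k/e$. Hence $|w|\le1/2$ and $w(n)\to0$.

Next, $\hat a_k(y)\ll L_k\min(H_k,1/|y|)$. So the integers $n$ within a factor $e$ of $Y=x_k^j$ contribute $O(\kappa\sqrt Y\log^2Y)$ to $\sum_nn^{-1/2}|V_k(\log n)|$. Summing over $k$ and $j$ gives $\sum_{p\le x}|b_p|\ll\kappa\sqrt x\log^4x$.

**Admissibility.** The series $D_b(s)-D_0(s)$ differs from $\sum_n\Lambda(n)w(n)n^{-s}$ only at the prime powers $p^j$ with $j\ge2$. The difference converges absolutely for $\sigma\ge1/2$. Indeed $\sum_p|b_p|p^{-1}\log p<\infty$, and the $k$th term of $w$ contributes $O(\kappa L_k^{-3})$.

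Let $z=x+it$ with $0<x\le2$. For $u>0$ we have $V_k(u)=V_k(u)\Theta(u-L_k+1)$. Apply (13) at $z-i\tau$ and integrate against $\mu_k$. By (16),
$$-\sum_n\frac{\Lambda(n)V_k(\log n)}{n^{1+z}}=-\int\frac{d\mu_k(\tau)}{z-i\tau}+O\big(\kappa L_k^{-2}\ell(t)\big).$$
As $\mu_k$ is even, the integral equals $\int z(z^2+\tau^2)^{-1}d\mu_k$. By (16), the sum over $k$ therefore converges locally uniformly, and $D_b$ is holomorphic for $\sigma>1/2$.

The error terms total at most $\ell(t)/2$. By (17), the real parts of the main terms total at most
$$\sum_k\int k_x(t-\tau)\,d\mu_k^-(\tau)\le\frac\kappa2\ell(t)+O(1).$$
Adding the bound for $D_0$ proves (2) with $d_0=\kappa+2$.

**The error term.** Take $x=x_k$ and $L=L_k$. Since $\psi(x)=x$,
$$\psi_b(x)-x=\sum_{n\le x}\Lambda(n)w(n)+O(\sqrt x).$$
The terms of $w$ with index above $k$ vanish for $n\le x$. Those with index below $k$ contribute $O(\sqrt xL)$, because $x_k$ is large in terms of its predecessors. By (14) and (16),
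$$\sum_{n\le x}\frac{\Lambda(n)V_k(\log n)}{\sqrt n}=\int\frac{x^{1/2+i\tau}}{1/2+i\tau}d\mu_k(\tau)+O(\kappa\sqrt x)=\int_{-\infty}^Le^{u/2}V_k(u)\,du+O(\kappa\sqrt x).$$
The range $u\le L-1$ contributes $O(\kappa)$. By (15), the remaining range contributes
$$\frac\kappa\pi\sqrt x\int_{H_{k-1}}^{H_k}\log\tau\int_{-1}^0e^{y/2}\hat\Phi(y)\cos(y\tau+\alpha_k)\,dy\,d\tau.$$
Integration by parts shows that the inner integral is $\tau^{-1}\sin\alpha_k+O(\tau^{-2})$. Also
$$\int_{H_{k-1}}^{H_k}\frac{\log\tau}\tau\,d\tau\sim\frac{L^2}8.$$
Hence $E_b(x_k)=(-1)^{k+1}\kappa/8\pi+o(1)$. ∎

### 3.3. From a transfer of weight to a long gap

**Proposition 13.** *For every $\kappa\ge1$ there is a sequence $b$, admissible of degree $1+160\kappa$, with $-1\le b_p\le1/2$ and $\sum_{p\le x}|b_p|\ll x^{3/5}$, such that $b_p=-1$ throughout $(x,x+\frac\kappa2\sqrt x\log x]$ for arbitrarily large $x$.*

*Proof.* Let $X_1$ be large in terms of $\kappa$, let $X_{k+1}=X_k^2$, and put $h_k=\kappa\sqrt{X_k}\log X_k$. By the prime number theorem and averaging, there is $x_k\in[X_k,2X_k]$ such that
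$$\sum_{p\in J_k}\log p\ge10h_k,\qquad J_k=(x_k+h_k,\,x_k+21h_k].$$
By the Brun–Titchmarsh inequality,
$$\sum_{p\in I_k}\log p\le5h_k,\qquad I_k=(x_k,\,x_k+h_k].$$
Put $b_p=-1$ on $I_k$. On $J_k$, let $b_p$ be the constant in $[0,1/2]$ for which $\sum_{p\in I_k\cup J_k}b_p\log p=0$. Put $b_p=0$ elsewhere. Then $\sum_{p\le x}|b_p|\ll\kappa\sqrt x$, and $h_k\ge\frac\kappa2\sqrt{x_k}\log x_k$.

For $\sigma\ge1/2$, the function $D_b-D_0$ equals $\sum_k\Delta_k$ plus an absolutely convergent sum over higher prime powers, where
$$\Delta_k(s)=\sum_{p\in I_k\cup J_k}b_pp^{-s}\log p=\sum_{p\in I_k\cup J_k}b_p(p^{-s}-x_k^{-s})\log p.$$
These two expressions give
$$|\Delta_k(s)|\le\min\big(10\kappa\log X_k,\ 210\kappa^2|s|X_k^{-1/2}\log^2X_k\big).$$
So $\sum_k\Delta_k$ converges locally uniformly. The terms with $X_k\ge|s|^4$ total $O(1)$. For $\sigma\le2$, the other terms total at most $80\kappa\,\ell(t)$. Since $D_b$ is bounded for $\sigma\ge2$, this proves (2). ∎

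## 4. Corollaries

We include the classical upper bounds for completeness.

**Proposition 14.** *Parts (a) of Theorems 4 and 5 hold.*

*Proof.* Let $b\in\mathcal R(d)$. By the Riemann–von Mangoldt formula, $\xi_b$ has $\frac d{2\pi}T\log T+O(T)$ zeros $\rho=\frac12+i\gamma$ with $0<\gamma\le T$. For the two smooth functions $g$ below, put $g^*(s)=\int g(y)y^{s-1}dy$. Mellin inversion and a shift to $\sigma=-1/2$ give
$$\sum_n\Lambda_b(n)g(n)=\int g-\sum_\rho g^*(\rho)+O(\log x).\tag{18}$$

First let $g$ rise from $0$ to $1$ on $[3/2,2]$, equal $1$ on $[2,x]$, and fall to $0$ on $[x,x+\sqrt x]$, with transitions of fixed shape. The left side of (18) is $\psi_b(x)+O(\sqrt x\log x)$, and $\int g=x+O(\sqrt x)$. Integration by parts gives
$$|g^*(\rho)|\le\frac{\sqrt x+O(1)}{|\rho|},\qquad g^*(\rho)\ll\frac x{|\rho|^2}.$$
Use the first bound for $|\gamma|\le\sqrt x$ and the second for the other zeros. This yields
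$$|\psi_b(x)-x|\le\frac d{8\pi}\sqrt x\log^2x+O(\sqrt x\log x).$$

Now let $h=cd\sqrt x\log x$ and $g(y)=g_0((y-x)/h)$, where $g_0\ge0$ is a fixed nonzero smooth function supported in $(0,1)$. Then
$$g^*(\rho)\ll\frac h{\sqrt x}\min\Big(1,\frac{x^2}{h^2|\rho|^2}\Big).$$
For large $x$, the sum over zeros is therefore at most an absolute multiple of $d\sqrt x\log x$. Higher prime powers contribute $o(\sqrt x)$ to (18). If $c$ is large enough, it follows that $\theta_b(x+h)>\theta_b(x)$. ∎

**Corollary 15.** *Parts (b) of Theorems 4 and 5 hold with $C'=2C+100$.*

*Proof.* For Theorem 4, take the sequence of Proposition 12 with $\kappa=d-2-C/\varepsilon$ and apply Theorem 3. By conclusion 1, the resulting sequence has
$$\limsup_{x\to\infty}E_{b'}(x)\ge\frac\kappa{8\pi}-\varepsilon\ge\frac{d-C'/\varepsilon}{8\pi},$$
and likewise for the lower limit. Conclusion 3 gives $b'_p\to0$. Alternatively, conclusion 3′ makes $b'$ $\varepsilon$-integral.

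For Theorem 5, take the sequence of Proposition 13 with $\kappa=d/400$. Then $1+160\kappa+C/\varepsilon\le d$. Apply Theorem 3 with conclusion 3′. By conclusion 2, the gaps are preserved. ∎

**Corollary 16.** *For $b\in\mathcal R(d)$, both $\dfrac{\theta_b(x)-x}{\sqrt x\log^2x}$ and $\dfrac{\pi_b(x)-\mathrm{Li}(x)}{\sqrt x\log x}$ equal $E_b(x)+o(1)$. Consequently, as $d\to\infty$,*
$$\sup_{b\in\mathcal R(d)}\ \limsup_{x\to\infty}\frac{|\pi_b(x)-\mathrm{Li}(x)|}{\sqrt x\log x}=\frac d{8\pi}+O(1).$$

*Proof.* We have $\theta_b(x)=\psi_b(x)+O(\sqrt x)$. As in [FKS], partial summation gives
$$\pi_b(x)-\mathrm{Li}(x)=\frac{\theta_b(x)-x}{\log x}+\int_2^x\frac{\theta_b(y)-y}{y\log^2y}dy+O(1).$$
By Theorem 4(a), the integral is $O(\sqrt x)$. Now apply Theorem 4 with $\varepsilon=1/4$. ∎

Our last statement involves no weights.

**Corollary 17.** *There is a multiset $\mathcal P$ of rational primes, with multiplicities $0$, $1$ and $2$, such that*
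$$\#\{p\in\mathcal P:p\le x\}-\mathrm{Li}(x)=\Omega_\pm(\sqrt x\log x),$$
*while $\prod_{p\in\mathcal P}(1-p^{-s})^{-1}$ continues to $\sigma>3/10$, has there only a simple pole at $1$, and has there no zeros off the critical line.*

*Proof.* Take a $\frac14$-integral $b$ from Theorem 4(b). Give $p$ multiplicity $1+b_p$ if $b_p\in\mathbb Z$, and multiplicity $1$ otherwise. The counting function is $\pi_b(x)+O(x^{1/4})$, so Corollary 16 gives the first claim. The Euler product equals
$$F_b(s)\prod_{b_p=-1}(1-p^{-2s})\prod_{b_p\notin\mathbb Z}(1-b_pp^{-s}).$$
The last two products converge absolutely and have no zeros for $\sigma>3/10$. ∎
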